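\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}

\begin{document}
\title{The topological periodic orbit conjecture in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a topological foliation of codimension two of a closed manifold. We show that if every leaf is compact, then every leaf has finite holonomy and the leaf space is Hausdorff. In particular, a continuous flow on a closed $3$-manifold whose orbits are all circles is a time change of a circle action. We also show that a surface homeomorphism which is pointwise-periodic on a continuum is periodic on it. This removes the differentiability hypothesis from the theorems of Epstein, Edwards--Millett--Sullivan, Vogt and Weaver.
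\end{abstract}
\maketitle

\section{\bf Introduction}

If every orbit of a dynamical system closes up, must the periods be bounded? Montgomery \cite{Mo} proved that they are for a homeomorphism of a connected manifold, and Mai \cite{Mai} obtained the same conclusion for graph maps. Naghmouchi \cite{Na2} showed that on a dendrite with countably many endpoints, pointwise recurrence already forces every point to be periodic. Blokh \cite{Bl} then described the pointwise-recurrent maps of all dendrites. On a dendrite the periods may be unbounded, as one sees by permuting larger and larger groups of branches of an infinite star. Weaver \cite{We} proved that this cannot happen for a continuum in an orientable surface that is invariant under an orientation-preserving $C^1$ diffeomorphism.

For flows, and more generally for foliations of closed manifolds by compact leaves, the question is known as the \emph{periodic orbit conjecture}. Using Weaver's theorem, Epstein \cite{Ep1} proved it for $C^1$ flows on $3$-manifolds. Edwards, Millett and Sullivan \cite{EMS} and Vogt \cite{Vo1} extended it to $C^1$ foliations of codimension two; see \cite{Vo3} for later developments. Sullivan \cite{Su1} found a counterexample in codimension four, and Epstein and Vogt \cite{EV} found one in codimension three.

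Montgomery's theorem is purely topological, whereas the results in codimension two depend on the derivative of the holonomy. As far as we know, their topological versions have remained open, even for flows on $3$-manifolds. We prove them in this paper. We first fix the terminology.

A \emph{continuum} is a non-empty compact connected metric space. It is \emph{nondegenerate} if it has more than one point. A \emph{dendrite} is a locally connected continuum without simple closed curves. A homeomorphism is \emph{pointwise-periodic} if each point is periodic, \emph{pointwise-recurrent} if each point lies in its own $\omega$-limit set, and \emph{periodic} if one of its positive iterates is the identity. Manifolds are topological, metrizable and without boundary.

A \emph{topological foliation of codimension two} of a $(p+2)$-manifold $M$, $p\ge1$, is given by charts onto $\R^p\times\R^2$, called \emph{flow boxes}, whose transition maps locally have the form $(u,y)\mapsto(a(u,y),b(y))$. The \emph{plaques} $\R^p\times\{y\}$ fit together into connected $p$-manifolds, the \emph{leaves}. We write $L_y$ for the leaf through $y$. A union of leaves is \emph{saturated}. A \emph{transversal disc} is a set $\{u\}\times\Delta$ in a flow box, where $\Delta$ is a closed disc. A compact leaf meets it in a finite set. Sliding transversal discs along paths in a leaf gives the \emph{holonomy maps}. The germs of those coming from loops at one point form the \emph{holonomy group} of the leaf.

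Our results are as follows.

\begin{thm}\label{main}
Let $\F$ be a topological foliation of codimension two of a closed manifold $M$. If all leaves are compact, then:
\begin{itemize}
\item[(i)] for each transversal disc $\Delta$, the numbers $\#(L\cap\Delta)$ are bounded independently of the leaf $L$;
\item[(ii)] every leaf has a finite holonomy group and arbitrarily small saturated neighborhoods. In particular the leaf space is Hausdorff.
\end{itemize}
\end{thm}

Statement (i) is the topological form of a uniform bound on the volume of the leaves.

\begin{cor}\label{flow}
Let $(\phi_t)$ be a continuous flow on a closed $3$-manifold $M$ all of whose orbits are circles. Then there is a continuous function $P:M\to(0,\infty)$, constant on orbits, such that $\phi_{P(x)}(x)=x$ for all $x$. Thus the periods are bounded, and the flow is a time change of the action $(t,x)\mapsto\phi_{tP(x)}(x)$ of $\R/\Z$.
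\end{cor}

\begin{rem}\rm
By Raymond's classification of circle actions \cite{Ra}, such a flow has the same orbits as a smooth circle action, up to a homeomorphism of $M$. Theorem \ref{main} fails in codimension three \cite{EV} and on non-compact manifolds (see \cite{EMS,Vo2}).
\end{rem}

\begin{thm}\label{weaver}
Let $f$ be a homeomorphism of a surface $\Sigma$, and let $K\subset\Sigma$ be an invariant continuum on which $f$ is pointwise-periodic. Then $f|_K$ is periodic. If $\Sigma$ is oriented and $f$ preserves the orientation, then all but finitely many points of $K$ have the same least period.
\end{thm}

\begin{cor}\label{dend}
A pointwise-recurrent homeomorphism of a dendrite $D\subset\R^2$ that extends to a homeomorphism of $\R^2$ is periodic.
\end{cor}

The general plan comes from \cite{Ep1,EMS,Vo1}: study the \emph{bad set}, where the size of the leaves is not locally bounded, and find a cohomology class that is positive on all its leaves. To our knowledge, the use of Sierpi\'nski's theorem in this setting also goes back to the differentiable proofs. Two facts replace the derivative. First, the rotation number about a fixed point is constant along any planar continuum of periodic points, even if their periods are unbounded (Lemma \ref{rot}). Together with a theorem of Le Calvez \cite{LC}, this controls the holonomy on invariant continua. Second, every leaf that stays near a given leaf lies on a holonomy-invariant continuum of definite size (Lemma \ref{local}).

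\section{\bf Preliminaries}

Let $X$ be a compact metric space partitioned into compact sets, called classes, and let $v:X\to\{1,2,\dots\}$ be constant on each class. A union of classes is called saturated. We assume:
\begin{itemize}
\item[(P1)] the union of the classes meeting an open set is open;
\item[(P2)] $v$ is lower semicontinuous;
\item[(P3)] if $x_n\to x$ and $v(x_n)$ is bounded, then each neighborhood of the class of $x$ contains the class of $x_n$ for all large $n$.
\end{itemize}
These hold for the orbits of a pointwise-periodic homeomorphism, with $v$ the least period. In Section 3 we check them for compact leaves.

For a closed saturated set $Y$, the \emph{bad set} $Y'$ consists of the points of $Y$ at which $v|_Y$ is not locally bounded. We call $Y$ \emph{bounded} if $v|_Y$ is bounded, that is, if $Y'=\emptyset$.

\begin{lem}\label{bad}
The set $Y'$ is closed, saturated and nowhere dense in $Y$. Every neighborhood $U$ of $Y'$ contains a compact saturated neighborhood of $Y'$ in $Y$.
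\end{lem}

\begin{proof}
The set $Y'$ is closed by definition, saturated by (P1), and nowhere dense by (P2) and Baire's theorem. We may take $U$ closed. Let $N$ be the union of the classes of $Y$ contained in $U$. It is closed by (P1). If it is not a neighborhood of $Y'$ in $Y$, there are points $x_n\to x\in Y'$ of $Y$ whose classes contain points $y_n\notin U$. We may assume $y_n\to y$. Then $y\notin Y'$, so $v(y_n)$ is bounded. By (P3), $x$ is in the class of $y$, which is impossible since $Y'$ is saturated.
\end{proof}

Call a property of closed saturated sets \emph{open} if it holds for the empty set and if, whenever it holds for $Y$, it holds for all closed saturated sets in some neighborhood of $Y$.

\begin{lem}\label{zorn}
If an open property fails for $Y_0$, then it fails for some non-empty $Y\subset Y_0$ while holding for every proper closed saturated subset of $Y$. It then holds for $Y'$ and for a compact saturated neighborhood of $Y'$ in $Y$.
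\end{lem}

\begin{proof}
Each neighborhood of the intersection of a chain of compact sets contains a member of the chain. So if the property fails along a chain, it fails for the intersection. Apply Zorn's lemma and Lemma \ref{bad}.
\end{proof}

In the next two lemmas, $f$ is a pointwise-periodic homeomorphism of a compact metric space $X$. For a continuous function $\varphi:X\to\R$, let $\bar\varphi(x)$ be its mean over the orbit of $x$.

\begin{lem}\label{mean}
If $c$ is not a value of $\bar\varphi$, then $\{\bar\varphi>c\}$ is open and closed in $X$.
\end{lem}

\begin{proof}
Say that a closed invariant set $Y$ \emph{splits} if $Y_+=Y\cap\{\bar\varphi>c\}$ and $Y_-=Y\cap\{\bar\varphi<c\}$ are both closed. We check that this is an open property. Suppose $Y$ splits. Choose disjoint closed neighborhoods $U_\pm$ of $Y_\pm$ with $f(U_+)\cap U_-=f(U_-)\cap U_+=\emptyset$. An orbit contained in $U_+\cup U_-$ lies in one of the two sets. Every invariant probability measure $\mu$ on $Y_+$ satisfies $\int\varphi\,d\mu=\int\bar\varphi\,d\mu>c$. A limit of the uniform measures on orbits that approach $Y_+$ is such a measure. Hence $\bar\varphi>c$ on all orbits in $U_+$, if $U_+$ is small enough. The same argument applies to $U_-$, and openness follows.

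Suppose $X$ does not split. Lemma \ref{zorn} gives a set $Y$ that does not split and a neighborhood $N$ of $Y'$ in $Y$ that does. The function $\bar\varphi|_Y$ is continuous on $Y\setminus Y'$, because the period is locally bounded there. So the sign of $\bar\varphi-c$ is locally constant on $Y$, a contradiction.
\end{proof}

\begin{lem}\label{coh}
Every class in the \v Cech group $\check H^1(X;\Z)$ has a finite orbit under $f^*$.
\end{lem}

\begin{proof}
Represent the class by a map $\theta:X\to\R/\Z$. Consider the following property of a closed invariant set $Y$: for some $n\ge1$, the map $\theta\circ f^n-\theta$ has a continuous real lift on $Y$. It is open, since such a lift extends to a neighborhood. If $n$ works, so do its multiples.

Suppose the property fails for $X$. Take $Y$ as in Lemma \ref{zorn}, with a neighborhood $N$ of $Y'$ that has the property. The closure $Y_1$ of $Y\setminus N$ misses $Y'$, so it is bounded. After replacing $f$ by a power, we have $f=\mathrm{id}$ on $Y_1$, and $\theta\circ f-\theta$ has a real lift $\varphi$ on $N$. The sum of $\varphi$ over any orbit is an integer, so $\bar\varphi$ is rational. By Lemma \ref{mean}, the integer part $j=\lfloor\bar\varphi+1/\sqrt2\rfloor$ is locally constant on $N$. On $N\cap Y_1$ the function $\varphi=\bar\varphi$ is integer valued and equals $j$. Hence $\varphi-j$ on $N$ and $0$ on $Y_1$ define a continuous lift of $\theta\circ f-\theta$ on $Y$, a contradiction.
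\end{proof}

Let $h$ be an orientation-preserving homeomorphism of $\R^2$ with a fixed point $z$. Choose a lift $\tilde h$ to the universal cover of $\R^2\setminus\{z\}$, and let $\tau$ be the positive generator of the deck group. If $y\ne z$ and $h^q(y)=y$, then $\tilde h^q(\tilde y)=\tau^r(\tilde y)$ for some integer $r$. The \emph{rotation number} of $y$ about $z$ is $\rho_z(y)=r/q$. Changing the lift adds an integer to $\rho_z$. Fixed points have integer rotation numbers.

\begin{thm}[Le Calvez \cite{LC}]\label{lc}
Let $h$ be an orientation-preserving homeomorphism of $\R^2$, and let $y$ be a periodic point that is not fixed. Then $h$ has a fixed point $z$ such that $\rho_z(y)\notin\Z$.
\end{thm}

\begin{lem}\label{rot}
Let $h$ be an orientation-preserving homeomorphism of $\R^2$, and let $K$ be a component of a compact invariant set of periodic points.
\begin{itemize}
\item[(a)] For each fixed point $z$ of $h$, the function $\rho_z$ is constant on $K\setminus\{z\}$.
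\item[(b)] If $h$ moves some point of $K$, then $h$ has a fixed point $z\in\R^2$ for which this constant is not an integer. In particular $K\setminus\{z\}$ contains no fixed point.
\end{itemize}
\end{lem}

\begin{proof}
Part (b) follows from (a) and Theorem \ref{lc}. To prove (a), take distinct points $a,b\in K\setminus\{z\}$. Replacing $h$ and $\tilde h$ by their $n$-th powers multiplies $\rho_z$ by $n$. So we may assume that $h$ fixes $a$ and $b$, and then $h(K)=K$.

Suppose $z\notin K$. The angular displacement $\varphi$ of $\tilde h$, measured in turns, is a continuous function on $K$, and $\bar\varphi=\rho_z$ is rational. Since $K$ is connected, Lemma \ref{mean} shows that $\rho_z$ is constant.

Suppose $z\in K$. Extend $h$ to $\mathbb S^2=\R^2\cup\{\infty\}$. Let $E\to\mathbb S^2$ be the double cover branched at $z,a,b,\infty$, so that $E$ is a torus. The map $h$ lifts to a homeomorphism $\hat h$ of $E$, which is pointwise-periodic on the preimage $\hat K$ of $K$. Each component of $\mathbb S^2\setminus K$ is an open disc containing at most one branch point. So each component of $E\setminus\hat K$ is an open disc, and $H^1_c(E\setminus\hat K;\Z)=0$. Therefore $H^1(E;\Z)\to\check H^1(\hat K;\Z)$ is injective. By Lemma \ref{coh}, some power $\hat h^n$, $n\ge1$, acts trivially on $H^1(E;\Z)$.

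The homomorphism to $\mathrm{PSL}(2,\Z)$ defined by this double cover is injective on mapping classes that fix each of the four branch points \cite[Proposition 2.7]{FM}. Hence $h^n$ is isotopic to the identity relative to $\{z,a,b,\infty\}$. Lifting the isotopy to the universal cover of $\R^2\setminus\{z\}$, we obtain a lift of $h^n$ that fixes all points above $a$ and $b$. Thus $\rho_z(a)=\rho_z(b)$.
\end{proof}

We shall use two classical facts about a continuum $K$; see \cite[Chapter V]{Nad}. The first is \emph{Sierpi\'nski's theorem}: a partition of $K$ into countably many non-empty closed sets has only one member. The second is \emph{boundary bumping}: each component of a proper closed subset of $K$ meets the frontier of that subset. In particular, if $K$ is nondegenerate, each of its points lies in arbitrarily small nondegenerate subcontinua.

\section{\bf Continua of compact leaves}

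In this section $\F$ is a topological foliation of codimension two of a manifold $M$, which need not be compact. We assume that the leaves are coherently oriented and that $\F$ is transversely oriented. We fix a compact saturated set $X$ whose leaves are all compact.

Cover $X$ by finitely many flow boxes $V_i=\R^p\times T_i$, where $T_i$ is the interior of a transversal disc. Let $T$ be the disjoint union of the $T_i$. For $y\in X$ put
\[
v(y)=v(L_y)=\#(L_y\cap T).
\]
Properties (P1) and (P2) are clear. Property (P3) follows from part (d) of the next lemma, which is the usual description of a foliation near a compact leaf.

\begin{lem}\label{tube}
Let $L\subset X$ be a leaf, $x\in L\cap T_i$, and let $U$ be an open neighborhood of $L$. There are an arbitrarily small closed disc $\Delta\subset T_i$ centered at $x$ and a finite symmetric set $S$ of orientation-preserving homeomorphisms of $T_i\cong\R^2$ fixing $x$, with the following properties. Let $G$ be the group generated by $S$, and put
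\[
I=\{y\in X\cap\Delta:\ Gy\subset\Delta\}.
\]
\begin{itemize}
\item[(a)] The germs of $G$ at $x$ form the holonomy group of $L$, and $s(y)\in L_y$ for $s\in S$ and $y\in\Delta$.
\item[(b)] For $y\in I$ we have $L_y\subset U$ and $L_y\cap\Delta=Gy$. The union of the leaves through a compact invariant subset of $I$ is compact.
\item[(c)] For $y\in I$ we have $[L_y]=\#(Gy)\,[L]$ in $H_p(U;\Z)$.
\item[(d)] Suppose that $y_n\in X\cap\Delta$ tend to $x$, and that $L_{y_n}$ has a bounded number of points in some fixed neighborhood of $x$ in $\Delta$. Then $y_n\in I$ for large $n$, the sets $Gy_n$ shrink to $x$, and $L_{y_n}$ is eventually contained in every neighborhood of $L$.
\end{itemize}
\end{lem}

\begin{proof}
Cover $L$ by the interiors of closed $p$-balls $P_1,\dots,P_r$, each inside a plaque, with $x\in\operatorname{int}P_1$, $P_1\subset V_i$ and $x\notin P_j$ for $j>1$. Join $x$ to each $P_j$ by a path in $L$, constant for $j=1$. For a small disc $\Delta_0$ about $x$, holonomy along these paths gives embeddings $\Phi_j:P_j\times\Delta_0\to U$ with
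\[
\Phi_j(w,x)=w,\qquad \Phi_j(P_j\times\{y\})\subset L_y,\qquad \Phi_1(x,y)=y.
\]
We may assume that $L\cap\Delta_0=\{x\}$ and that the image of $\Phi_j$ misses $\Delta_0$ for $j>1$.

If $w\in P_j\cap\operatorname{int}P_k$, there is a holonomy map $s$ of a loop at $x$ such that $\Phi_j(w',y)\in\Phi_k(\operatorname{int}P_k\times\{s(y)\})$ for all $(w',y)$ near $(w,x)$. By compactness, finitely many such maps serve for all points of $P_j\times\Delta$ and all $j$, if $\Delta\subset\Delta_0$ is small. Add the holonomy maps of finitely many generators of $\pi_1(L,x)$. Extend all these maps from a small closed disc to the plane by the Schoenflies theorem, add the inverses, and shrink $\Delta$. This defines $S$ and gives (a).

For $y\in I$, the orbit $Gy$ lies in $L_y\cap\Delta$, so it is finite. The union of the sets $\Phi_j(P_j\times Gy)$ is compact and open in $L_y$. Therefore
\begin{equation}\label{leaf}
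L_y=\bigcup_{j}\Phi_j(P_j\times Gy),
\end{equation}
which proves (b).

Since $L$ is an ANR, there is a retraction $R$ of a neighborhood $W$ of $L$ onto $L$ that agrees with the projection to $P_1$ on the image of $\Phi_1$. After shrinking $W$, the map $R$ is homotopic in $U$ to the inclusion, and $R^{-1}(x)\subset\Delta_0$. Shrink $\Delta$ so that all the sets $\Phi_j(P_j\times\Delta)$ lie in $W$. For $y\in I$, the preimage of $x$ under $R|_{L_y}$ is $Gy$, and each of its points has local degree $+1$. This proves (c).

In (d), let $k$ be the bound. For large $n$, the images of $y_n$ under words of length at most $k$ in $S$ lie in the given neighborhood, and hence on $L_{y_n}$. There are at most $k$ of them, so they make up the whole orbit. They tend to $x$, and the last assertion follows from \eqref{leaf}.
\end{proof}

We call $(x,\Delta,G)$ a \emph{tube} at $L$. Orientations were used only for (c) and to make $S$ orientation-preserving.

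Now let $C\subset X$ be a saturated continuum that is not a single leaf, and let $L\subset C$ be a leaf. We use only tubes for which $\Delta$ misses some leaf of $C$, and we write $I$ for $I\cap C$. This is a compact $G$-invariant set with finite orbits, so Lemma \ref{rot} applies to its components and to every element of $G$. Denote by $K_y$ the component of $y$ in $I$.

\begin{lem}\label{local}
Let $y\in I$.
\begin{itemize}
\item[(a)] The set $GK_y$ meets $\partial\Delta$. In particular $K_y$ is nondegenerate if $Gy\subset\operatorname{int}\Delta$.
\item[(b)] If $K_y$ is nondegenerate, the subgroup fixing $K_y$ pointwise has a finite index $\kappa(y)$ in $G$. It is the stabilizer of all but finitely many points of $K_y$.
\item[(c)] Suppose that $y_n\in I\setminus\{x\}$, that the sets $Gy_n$ shrink to $x$, and that $\kappa(y_n)$ is bounded. Then $\#(Gy_n)=\kappa(y_n)=\kappa(x)$ for all large $n$.
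\end{itemize}
\end{lem}

\begin{proof}
(a) Suppose not, and put $C_i=C\cap T_i$. The set $GK_y$ is a finite union of components of $I$. So it lies in a subset $B\subset\operatorname{int}\Delta$ that is open and closed in $I$. Choose a compact neighborhood $V\subset\operatorname{int}\Delta$ of $B$ in $C_i$ with $V\cap I=B$. Let
\[
J=\{w\in V:\ Gw\subset V\}.
\]
Then $J$ is compact and invariant, and $y\in J\subset B$. In particular $J$ misses the closure of $C_i\setminus V$. For $w\in V\setminus J$, let $e(w)$ be the least length of a word in $S$ that takes $w$ out of $V$. By Lemma \ref{tube}(a), a shortest such word takes $w$ into $C_i\setminus V$. The sets $\{e\le n\}$ are open in $V$.

We claim that $e$ is bounded. Otherwise, for each $n$ there are points $w_1^n,\dots,w_n^n\in V$ with $e(w_j^n)=j$ and $w_{j+1}^n\in Sw_j^n$. A diagonal limit gives points $w_j\in V$ with $w_{j+1}\in Sw_j$. Some element of $S$ takes $w_1$ into the closure of $C_i\setminus V$, so $w_1\notin J$. Hence no $w_j$ is in $J$, and $e(w_j)\ge j$ by openness. But the $w_j$ all lie on one leaf, which meets $V$ in a finite set. This contradiction proves the claim.

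Thus finitely many words suffice to take the points of $V\setminus J$ into $C_i\setminus V$. Any limit of such points is taken by one of these words into the closure of $C_i\setminus V$, so it is not in $J$. Therefore $J$ is open in $V$, and hence in $C_i$. The union of the leaves through $J$ is then open in $C$. It is compact by Lemma \ref{tube}(b), it is non-empty, and it misses a leaf of $C$. This contradicts the connectedness of $C$.

(b) Let $H$ be the stabilizer of the set $K_y$, and let $\bar H$ be the countable group that it induces on $K_y$. The stabilizer of each point of $K_y$ lies in $H$. By Lemma \ref{rot}(b), a non-trivial element of $\bar H$ has at most one fixed point. Since $K_y$ is uncountable, some point has trivial stabilizer in $\bar H$. Its orbit is finite, so $\bar H$ is finite, and (b) follows.

(c) We may pass to subsequences freely. Let $k$ bound $\kappa(y_n)$. By (a), after moving $y_n$ within its orbit we may assume that $K_n=K_{y_n}$ meets $\partial\Delta$. We may also assume that $K_n$ converges in the Hausdorff metric. The limit $K_\infty$ is a nondegenerate subcontinuum of $K_x$. For every $g\in G$, the map $g^{k!}$ fixes $K_n$ pointwise. Let $G_0$ be the subgroup fixing $K_x$ pointwise. It has finite index, so it is finitely generated.

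\textit{Claim 1. For large $n$, the group $G_0$ fixes $K_n$ pointwise.}

Otherwise one generator $g$ of $G_0$ moves a point of $K_n$ for infinitely many $n$. By Lemma \ref{rot}(b), $g$ has fixed points $z_n$ such that $\rho_{z_n}$ is not an integer on $K_n\setminus\{z_n\}$. We may assume $z_n\to z\in\R^2\cup\{\infty\}$. Choose $w\in K_\infty\setminus\{z\}$ and $w_n\in K_n$ with $w_n\to w$. Since $g(w)=w$, there are discs $B\subset B'$ about $w$ such that $g(B)\subset B'$ and $z_n\notin B'$ for large $n$. The $g$-orbit of $w_n$ has at most $k$ points, so it lies in $B$ for large $n$.

Take lifts $\tilde B\subset\tilde B'$ to the universal cover of $\R^2\setminus\{z_n\}$. Some lift of $g$ maps $\tilde B$ into $\tilde B'$. For this lift, the point of $\tilde B$ above $w_n$ is periodic. Thus $\rho_{z_n}(w_n)$ is an integer, a contradiction.

\textit{Claim 2. For large $n$, no element of $G\setminus G_0$ fixes $y_n$.}

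Otherwise, by Claim 1 and the finiteness of the index, a single $g\notin G_0$ fixes $y_n$ for infinitely many $n$. This $g$ fixes $x$ and moves some point of $K_x$. By Lemma \ref{rot}(b), its rotation number $\rho_x$ is not an integer on $K_x\setminus\{x\}$. On the other hand $y_n\ne x$ is fixed, so $\rho_x$ is an integer on $K_n\setminus\{x\}$ by Lemma \ref{rot}(a). But $\rho_x$ is locally constant on $\mathrm{Fix}(g^{k!})\setminus\{x\}$, and the sets $K_n$ accumulate on $K_\infty\setminus\{x\}$. This is a contradiction.

By the two claims, $G_0$ is both the stabilizer of $y_n$ and the pointwise stabilizer of $K_n$. This proves (c).
\end{proof}

\begin{lem}\label{order}
The number $\kappa(x)$ depends only on $C$ and $L$; denote it by $o(L)$. If $y\in I$ and $Gy\subset\operatorname{int}\Delta$, then $\kappa(y)=\#(Gy)\,o(L_y)$.
\end{lem}

\begin{proof}
Take any tube $(x^*,\Delta^*,G^*)$ at $L_y$, with associated $I^*$ and $\kappa^*$. Let $w\mapsto w^*$ be the holonomy along a path from $y$ to $x^*$. Let $Y$ be a small nondegenerate subcontinuum of $K_y$ containing $y$. The leaves through $Y$ meet $\Delta$ in at most $\kappa(y)$ points. By Lemma \ref{tube}(d), if $Y$ is small enough then its image $Y^*$ lies in $I^*$, and these leaves are as close to $L_y$ as we wish. So $Y^*$ lies in the component of $x^*$ in $I^*$. For all but finitely many $w\in Y$ we therefore have
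\[
\#(Gw)=\kappa(y),\qquad \#(G^*w^*)=\kappa^*(x^*).
\]
The set $Gw=L_w\cap\Delta$ is close to the finite set $Gy=L_y\cap\Delta$. Holonomy along paths from $x^*$ shows that it has exactly $\#(G^*w^*)$ points near each point of $Gy$. Hence $\kappa(y)=\#(Gy)\,\kappa^*(x^*)$. The case $y=x$ shows that $\kappa(x)$ is independent of the tube.
\end{proof}

\begin{lem}\label{limit}
Let $L_n\ne L$ be leaves of $C$ containing points that converge to a point of $L$. Suppose that $o(L_n)v(L_n)$ is bounded. Then, for large $n$, we have $o(L_n)=1$ and $L_n\cap\Delta$ consists of exactly $o(L)$ points, which tend to $x$. For each open neighborhood $U$ of $L$, we have $[L_n]=o(L)[L]$ in $H_p(U;\Z)$ for large $n$.

If $C$ is bounded, the hypothesis on $o(L_n)v(L_n)$ always holds, and $o=1$ on all but finitely many leaves of $C$.
\end{lem}

\begin{proof}
There are points $y_n\in L_n\cap\Delta$ tending to $x$. By Lemma \ref{tube}(d), they lie in $I$ for large $n$ and their orbits shrink to $x$. By Lemma \ref{order}, $\kappa(y_n)=\#(Gy_n)\,o(L_n)$, which is bounded. Lemma \ref{local}(c) gives $o(L_n)=1$ and $\#(Gy_n)=o(L)$. The relation in homology follows from Lemma \ref{tube}(c), applied to a tube chosen for $U$.

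By Lemma \ref{local}(b), $o(L)$ is the size of some orbit in $K_x$. So $o\le\sup_Cv$. If $C$ is bounded, it follows that the leaves with $o>1$ cannot accumulate on any leaf, and there are finitely many of them.
\end{proof}

Let $Y\subset X$ be compact and saturated. For $\alpha\in\check H^p(Y;\Q)$ and a leaf $L\subset Y$, put $\alpha(L)=\langle\alpha|_L,[L]\rangle$. We call $\alpha$ \emph{positive} if $\alpha(L)>0$ for all leaves of $Y$. By continuity of \v Cech cohomology, $\alpha$ extends to an open neighborhood of $Y$ in $M$. We fix such an extension.

The next lemma is a topological version of the foliation cycle argument of \cite{EMS,Su2}. Its first step is a form of Haefliger's integration along the leaves \cite{Ha}. For the sheaf theory, see \cite{Br}.

\begin{lem}\label{comp}
If $\alpha$ is positive on $Y$, there are a neighborhood $U$ of $Y$ and a constant $c\ge1$ such that
\[
c^{-1}v(L)\le\alpha(L)\le c\,v(L)
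\]
for every leaf $L\subset X\cap U$. In particular, carrying a positive class is an open property.
\end{lem}

\begin{proof}
Choose a compact neighborhood of $Y$ on which $\alpha$ is defined. Let $Z$ be the union of the leaves of $X$ that it contains. Then $Z$ is compact and saturated.

\textit{Claim 1. There is a continuous function $\psi$ with compact support on $T\cap Z$ such that $\alpha(L)=\sum_{y\in L\cap T}\psi(y)$ for all leaves $L\subset Z$.}

Let $\mathcal C$ be the sheaf on $Z$ of continuous real functions that are locally constant along the leaves. Let $V\subset V_i\cap Z$ be open in $Z$, and let $\pi:V\to T_i\cap Z$ be the projection. On $V$, the sheaf $\mathcal C$ is the inverse image of the sheaf of continuous functions on $T_i\cap Z$. The sheaves $R^q\pi_!\mathcal C$ are modules over the latter, so they are soft. They vanish for $q>p$, since the fibers of $\pi$ are open subsets of $\R^p$. Consequently
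\[
H^{p+1}_c(V;\mathcal C)=0,\qquad H^p_c(V_i\cap Z;\mathcal C)=C_c(T_i\cap Z).
\]
Adding one flow box at a time, the Mayer--Vietoris sequence shows that
\[
\bigoplus_iC_c(T_i\cap Z)\longrightarrow H^p(Z;\mathcal C)
\]
is onto. Let $\psi$ be a preimage of the class induced by $\alpha$. For a leaf $L$, evaluation of functions maps $\mathcal C|_L$ to the constant sheaf $\R$. It takes this class to $\alpha|_L$. It takes the class of $\psi$ to the sum, over $y\in L\cap T$, of $\psi(y)$ times the orientation class of the plaque through $y$. Claim 1 follows, and with it the upper bound.

\textit{Claim 2. The lower bound holds near $Y$.}

Otherwise there are leaves $L_n\subset Z$, contained in neighborhoods that shrink to $Y$, with $\alpha(L_n)<v(L_n)/n$. Let $\mu_n$ be the uniform probability measure on $L_n\cap T$. Along a subsequence, $\mu_n$ converges vaguely to a finite measure $\mu$ on $T\cap Y$, invariant under holonomy. By Claim 1, $\int\psi\,d\mu\le0$.

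Each point of the compact set $\overline{T_i}\cap X$ has a transversal neighborhood that holonomy maps injectively into a compact subset of $T$. So there are a compact set $T_0\subset T$ and a constant $b$ with $v(L)\le b\,\#(L\cap T_0)$ for all leaves of $X$. Hence $\mu\ne0$. Since $\mu$ is invariant and the sets $L_y\cap T$ are finite, we can average over these sets without changing the integral:
\[
\int\psi\,d\mu=\int\frac{\alpha(L_y)}{v(L_y)}\,d\mu(y)>0 .
\]
This is a contradiction.
\end{proof}

\begin{prop}\label{const}
Let $C\subset X$ be a saturated continuum that is not a single leaf, and let $\alpha$ be a positive class on $C$. Then $o(L)\alpha(L)$ has the same value $m$ for all leaves $L\subset C$. Consequently $C$ is bounded, $\alpha\le m$ on all leaves of $C$, and $\alpha=m$ on all but finitely many of them.
\end{prop}

\begin{proof}
For $m\in\Q$, let $R_m$ be the union of the leaves of $C$ with $o(L)\alpha(L)=m$. We show that $R_m$ is closed. Suppose that leaves $L_n\subset R_m$ contain points converging to a point of a leaf $L$. We may assume $L_n\ne L$. By Lemma \ref{comp}, $o(L_n)v(L_n)\le cm$. By Lemma \ref{limit}, for large $n$ we have $o(L_n)=1$ and
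\[
m=\alpha(L_n)=o(L)\alpha(L).
\]
So $L\subset R_m$. By Sierpi\'nski's theorem, only one $R_m$ is non-empty. Then $v\le c\alpha\le cm$ on $C$, and the last assertion follows from Lemma \ref{limit}.
\end{proof}

\section{\bf Proof of Theorem \ref{main} and Corollary \ref{flow}}

We keep the setting of Section 3 for the next two lemmas.

\begin{lem}\label{up}
Let $C\subset X$ be a saturated continuum. If $C'$ carries a positive class, then $C$ is bounded.
\end{lem}

\begin{proof}
Suppose $C'\ne\emptyset$. Then $C$ is not a single leaf. By Lemmas \ref{bad} and \ref{comp}, there are a compact saturated neighborhood $N$ of $C'$ in $C$ and a class $\alpha$ with $c^{-1}v\le\alpha\le cv$ on the leaves of $N$. If $N=C$, Proposition \ref{const} gives a contradiction. So $N\ne C$.

The frontier of $N$ in $C$ is compact and misses $C'$. It therefore has a saturated open neighborhood $W$ in $C$ on which $v\le b$ for some $b$. Let $D$ be a component of $N$. It is a saturated continuum, and it meets $W$ by boundary bumping. If $D$ is a single leaf, then $v\le b$ on $D$. Otherwise infinitely many leaves of $D$ lie in $W$, because $D$ is connected. By Proposition \ref{const}, the maximum of $\alpha$ over the leaves of $D$ is attained at one of these. Hence $\alpha\le cb$ and $v\le c^2b$ on $D$.

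Thus $v$ is bounded on $N$. This is impossible, since $N$ is a neighborhood of $C'$ in $C$.
\end{proof}

\begin{lem}\label{pos}
A bounded saturated continuum $C\subset X$ that is nowhere dense in $M$ carries a positive class.
\end{lem}

\begin{proof}
This is clear for a single leaf, so suppose that $C$ has more than one. Let $\pi:C\to Q$ be the projection onto the space of leaves of $C$. By (P3), the decomposition of $C$ into leaves is upper semicontinuous. So $Q$ is compact and metrizable.

Take a tube at a leaf $L\subset C$. By Lemma \ref{tube}(d), the set $I$ is a neighborhood of $x$ in $C\cap T_i$. Hence $I/G$ is homeomorphic to a neighborhood of $\pi(L)$ in $Q$. The set $I$ is compact and nowhere dense in the plane, so $\dim I\le1$. The map $I\to I/G$ is open and finite-to-one, so it preserves dimension \cite[Section 1.12]{En}. Thus $\dim Q\le1$, and $H^j(Q;\mathcal S)=0$ for every sheaf $\mathcal S$ and every $j\ge2$. The Leray spectral sequence of $\pi$ now shows that
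\begin{equation}\label{edge}
\check H^p(C;\Q)\longrightarrow H^0(Q;R^p\pi_*\Q)
\end{equation}
is onto.

The stalk of $R^p\pi_*\Q$ at $\pi(L)$ is $H^p(L;\Q)$. Let $\sigma(L)$ be the element of this stalk whose value on $[L]$ is $1/o(L)$. Extend it to a class $\beta$ on a neighborhood of $L$. By Lemma \ref{limit}, every other leaf $L^*\subset C$ close to $L$ satisfies
\[
\beta(L^*)=o(L)\beta(L)=1=1/o(L^*).
\]
So $\sigma$ is a continuous section. Any preimage of $\sigma$ under \eqref{edge} is a positive class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) A covering of $M$ with at most four sheets orients the foliation, both along and across the leaves. The lifted leaves are compact, and transversal discs lift. So it is enough to prove (i) when $\F$ is oriented and $M$ is connected. We take $X=M$, and we choose $T$ so that one of the $T_i$ contains the given disc. We must show that $M$ is bounded.

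We claim that $M'$ carries a positive class. Suppose not. By Lemmas \ref{comp} and \ref{zorn}, there is a non-empty compact saturated set $C\subset M'$ that carries no positive class, although all its proper closed saturated subsets do. The set $C$ is connected, since positive classes on two complementary closed subsets would combine into one on $C$. The bad set $C'$ carries a positive class, so $C$ is bounded by Lemma \ref{up}. Also $C\subset M'$ is nowhere dense in $M$ by Lemma \ref{bad}. Lemma \ref{pos} now gives a positive class on $C$, a contradiction.

This proves the claim. Lemma \ref{up}, applied to $C=M$, shows that $M$ is bounded.

(ii) We use parts (a), (b) and (d) of Lemma \ref{tube}, which need no orientation. Take a tube at a leaf $L$, chosen for a given neighborhood $U$. By (i) and part (d), the set $I$ is a neighborhood of $x$ in $\Delta$. The leaves through its interior form an open saturated neighborhood of $L$ inside $U$. The orbits of $G$ on $I$ have bounded size. A finitely generated group has only finitely many subgroups of each finite index, so $G$ acts on $I$ through a finite group. Hence the holonomy group of $L$ is finite.
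\end{proof}

\begin{proof}[Proof of Corollary \ref{flow}]
By Whitney's theorem \cite{Wh}, a continuous flow without fixed points on a $3$-manifold has, through each point, a local cross-section that is a $2$-cell. So the orbits form a topological foliation of codimension two. We may assume that $M$ is connected.

Suppose first that $M$ is orientable. The foliation is then oriented, and $C=M$ is bounded by Theorem \ref{main}. Let $\lambda(y)$ be the least period of $y$, and put $P(y)=o(L_y)\lambda(y)$. Let $L_n\ne L$ be orbits containing points that converge to a point of $L$, and take a tube at $L$. By Lemma \ref{limit}, for large $n$ we have $o(L_n)=1$, and $L_n$ meets $\Delta$ in exactly $o(L)$ points, which tend to $x$. Their first return times to $\Delta$ tend to $\lambda(x)$. So the least period of $L_n$ tends to $o(L)\lambda(x)$, and $P$ is continuous.

If $M$ is not orientable, lift the flow to the orientation double cover. The function $P$ on the cover is continuous, and it equals the least period outside finitely many orbits. It is therefore invariant under the deck involution, and it descends to $M$.
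\end{proof}

\section{\bf Proof of Theorem \ref{weaver} and Corollary \ref{dend}}

\begin{proof}[Proof of Theorem \ref{weaver}]
We may assume that $K$ is nondegenerate. Suppose first that $\Sigma$ is oriented and that $f$ preserves the orientation. Let $M$ be the mapping torus of $f$, foliated by the orbits of the suspension flow. The suspension $C$ of $K$ is a saturated continuum consisting of infinitely many compact leaves. Let $\alpha$ be the pullback to $C$ of the generator of $H^1(\R/\Z;\Z)$. For $y\in K$, the number $\alpha(L_y)$ is the least period of $y$. So $\alpha$ is positive.

Apply Proposition \ref{const} with $X=C$. It gives an integer $m$ that is divisible by the least period of every point of $K$, and equal to it for all but finitely many points.

In general, $f$ lifts to an orientation-preserving homeomorphism $\hat f$ of the orientation double cover of $\Sigma$. The preimage of $K$ has at most two components. The map $\hat f^2$ preserves each of them and is pointwise-periodic on it. By the first case it is periodic there, and so $f|_K$ is periodic.
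\end{proof}

\begin{proof}[Proof of Corollary \ref{dend}]
We may assume that $D$ is nondegenerate. Let $f$ denote the extension. By \cite[Theorem 1.6]{Na1}, every cut point of a dendrite is periodic under a pointwise-recurrent monotone map, and in particular under $f|_D$. Put $g=f^2$, which preserves the orientation.

Fix two distinct cut points $a$ and $b$. For a cut point $y$, let $D_y$ be the smallest subcontinuum of $D$ containing the $g$-orbits of $a$, $b$ and $y$. It is an invariant tree made of cut points of $D$, so $g$ is pointwise-periodic on it. By Theorem \ref{weaver}, all but finitely many points of $D_y$ have the same least period $m$, and $g^m(y)=y$. Since $D_y$ contains the arc $[a,b]$, the number $m$ does not depend on $y$. The cut points are dense in $D$, so $g^m$ is the identity on $D$.
\end{proof}

\end{document}
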